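\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pRe}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Embedded minimal surfaces with three ends]{Embedded minimal surfaces with three ends outside the Costa--Hoffman--Meeks family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 53C42}
\keywords{Minimal surfaces, finite total curvature, embeddedness, Costa--Hoffman--Meeks surfaces, Jacobi functions, period problem}

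\begin{document}

\begin{abstract}
We construct a $1$-parameter family of complete embedded minimal surfaces in $\R^3$ with genus two and three catenoidal ends, whose only non-trivial symmetry is a reflection. Hence the Costa--Hoffman--Meeks surfaces and their known deformations do not exhaust the embedded minimal surfaces of finite total curvature with three ends, nor those of total curvature $-16\pi$. The examples have four catenoidal necks along a line. One of them is half as wide as the others and lies very far from them. Embeddedness is obtained by showing that the nodal domains of the Jacobi function of vertical translations are three ordered graphs.
\end{abstract}

\maketitle

\section{Introduction}

In 1983, Schoen~\cite{Schoen} proved that the catenoid is the only connected complete embedded minimal surface in $\R^3$ with finite total curvature and two ends. The plane is the only one with a single end, so the first case that remains to be classified is that of three ends. Here the genus $g$ must be positive, by a theorem of López and Ros~\cite{LR}. Costa~\cite{Costa84} discovered an example with $g=1$, and Hoffman and Meeks~\cite{HM} proved that it is embedded and found an analogue for every $g\geq1$. Each of these surfaces belongs to a $1$-parameter family of embedded surfaces in which the flat middle end becomes catenoidal, see~\cite{HK}. We will call all the members of these families \emph{Costa--Hoffman--Meeks surfaces}. Those of genus $g$ have $g+1$ vertical planes of symmetry, and hence at least $2g+2$ symmetries.

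It is a long-standing question whether there are any other embedded examples with three ends (see~\cite[Section~5.2]{HK} and~\cite{Perez} for the classification problems in this area). Costa~\cite{Costa91} proved that there are none if $g=1$. For arbitrary genus, Martín and Weber~\cite{MW} showed that there are none with at least $2g+2$ symmetries. The best known candidate with fewer vertical planes of symmetry was the Horgan surface, of genus two, whose periods cannot be closed, as shown by Weber~\cite{Weber}. Many embedded surfaces with more ends have been produced by Kapouleas~\cite{Kapouleas} and Traizet~\cite{Traizet02}, but to our knowledge no construction has given a new one with three ends.

In this paper we show that uniqueness fails in genus two, the first case left open by Costa's theorem. Recall that a horizontal embedded end of finite total curvature is the graph of a function $\gamma\log|w|+O(1)$ of $w=x_1+ix_2$, where $\gamma$ is called its \emph{logarithmic growth}.

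\begin{theorem}\label{thm:existence}
There is a real-analytic family $\Sigma_d$, defined for all large $d\in\R$, of complete minimal surfaces immersed in $\R^3$ with genus two, total curvature $-16\pi$, and three horizontal catenoidal ends. They are symmetric about the plane $x_2=0$ and have the following behaviour as $d\to+\infty$:
\begin{enumerate}[label=(\roman*)]
\item The logarithmic growths of the ends tend to $-3$, $-1$ and $4$.
\item There are four necks in $\Sigma_d$ which converge, after translations, to pieces of vertical catenoids with waist radii $2$, $1$, $2$ and $2$. They are located, respectively, at
\[
x_1\sim\sqrt{2\log d},\qquad x_1\sim\frac{d^2}{\sqrt{8\log d}},\qquad x_1\sim d,\qquad x_1\sim-d.
\]
The first two join the bottom and middle sheets of $\Sigma_d$, and the last two join the middle and top sheets.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:embeddedness}
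If $d$ is large enough, then $\Sigma_d$ is properly embedded and its symmetry group has order two. In particular, it is not similar to any Costa--Hoffman--Meeks surface. The family contains uncountably many pairwise non-similar surfaces.
\end{theorem}

Our approach to embeddedness resembles the work of Manzano and Torralbo~\cite{MT} on horizontal unduloids in $\mathbb S^2\times\R$ and $\mathbb H^2\times\R$. They recognize a fundamental annulus as a nodal domain of the Jacobi function of a Killing field, deduce that it is a graph along that field, and then separate its copies by the maximum principle. Our Killing field is that of vertical translations. In~\cite{MT} the sign of the Jacobi function is found on a conjugate surface, whereas here it is read off the Weierstrass data. On the other hand, our three nodal domains are not congruent and no mirror planes separate them, so they have to be compared with each other. The resulting criterion (Proposition~\ref{prop:criterion}) needs no estimate of the distance between the sheets, which is convenient because $\Sigma_d$ has several length scales.

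As for existence, the closest earlier work is Traizet's construction~\cite{Traizet02} of surfaces made of parallel planes and small necks, from which we take the opening of nodes and the interpretation of periods as forces (see also~\cite{Traizet04,Traizet10}). In~\cite{Traizet02}, the necks between two given planes have the same limit size, their mutual distances are comparable, and they form a non-degenerate balanced configuration. Our surfaces lie outside this setting, and their periods do not close because of the leading forces alone. To reach the next term we use the spinor representation, see Kusner and Schmitt~\cite{KS}, in which gluing the planes is a linear problem. It is solved by a Neumann series, as in the sewing of Szeg\H{o} kernels by Tuite and Zuevsky~\cite{TZ}.

The following picture motivates the construction, though it is not used in the proofs. The Costa--Hoffman--Meeks tori degenerate into three planes joined by three necks, placed at $0$ and $\pm d$. In this limit the two lower ends become almost parallel, and their distance for $|w|\gg d$ is approximately a constant plus
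\[
\frac{8\log d}{d^2}\,\log|w|+2\pRe\frac{d^2}{w^2}.
\]
This function has saddle points on the real axis at a distance of order $d^2/\sqrt{\log d}$, where a fourth neck may be at equilibrium. The new neck changes both coefficients above by amounts comparable to their size, so all four necks must be balanced at once. This mechanism is specific to genus two, and we do not decide whether uniqueness holds for $g\geq3$ or for surfaces with a flat middle end.

\section{A linear problem on three perforated planes}\label{sec:linear}

Consider three copies $C_1,C_2,C_3$ of the complex plane, which will be called \emph{sheets}. For each $i\in\{1,2,3,4\}$, the $i$-th neck will join two \emph{holes} $(i,-)$ and $(i,+)$, with centers $p_i^-$ and $p_i^+$ and the same radius $\rho_i$. They are distributed as follows:
\[
p_1^-,p_2^-\in C_1,\qquad p_1^+,p_2^+,p_3^-,p_4^-\in C_2,\qquad p_3^+,p_4^+\in C_3.
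\]
Signs will be identified with $\pm1$. We write $(j,\sigma)\sim(i,s)$ if these are two different holes of the same sheet.

Given a large real number $d$, set
\[
L=\log d,\qquad \lambda=\frac{\sqrt L}{d}.
\]
The centers and radii depend on nine unknowns $q=(u,v,k,t,\rho,\delta_1,\delta_2,\delta_3,\delta_4)$ through
\begin{equation}\label{eq:parameters}
\begin{gathered}
p_1^+=d\lambda v,\qquad p_2^+=R:=\frac{d}{\lambda u},\qquad p_3^-=d,\qquad p_4^-=-d,\\
p_i^-=p_i^++d\lambda^2\delta_i\quad(i=1,2),\qquad p_i^+=p_i^-+d\lambda^2\delta_i\quad(i=3,4),\\
\rho_1=1+\lambda^2k,\qquad\rho_2=\rho,\qquad\rho_3=1+\lambda t,\qquad\rho_4=1-\lambda t.
\end{gathered}
\end{equation}
We let $q$ range over the ball $\mathcal U\subset\C^9$ of radius $\frac1{10}$ centered at
\[
q_0=\bigl(2\sqrt2,\sqrt2,4,0,\tfrac12,0,0,-4,4\bigr).
\]
Only real values of $q$ will give surfaces, but complex values will spare us the estimates of derivatives. All asymptotic expressions refer to $d\to+\infty$ and are uniform in $q\in\mathcal U$.

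Put $D_2=d/\lambda$ and $D_i=d$ for $i\neq2$. If $(j,\sigma)\sim(i,s)$, then $|p_i^s-p_j^\sigma|$ is comparable to $\max\{D_i,D_j\}$. Define
\begin{equation}\label{eq:beta}
\beta_i^s=\sum_{(j,\sigma)\sim(i,s)}\frac{\sigma\rho_j}{p_i^s-p_j^\sigma}.
\end{equation}
We seek sixteen bounded holomorphic functions $a_i^s,b_i^s$ on $\Delta=\{\zeta\in\C:|\zeta|<2\}$ such that
\begin{equation}\label{eq:system}
\begin{aligned}
a_i^s(\zeta)&=1-\sum_{(j,\sigma)\sim(i,s)}\frac{\sigma\rho_j}{y}\,b_j^{-\sigma}\Bigl(\frac{\rho_j^2}{y}\Bigr),\\
b_i^s(\zeta)&=\sum_{(j,\sigma)\sim(i,s)}\frac{\sigma\rho_j}{y}\,a_j^{-\sigma}\Bigl(\frac{\rho_j^2}{y}\Bigr),
\end{aligned}
\end{equation}
where $y=\zeta+p_i^s-p_j^\sigma$ in each summand.

\begin{lemma}\label{lem:system}
If $d$ is large enough, then~\eqref{eq:system} has a unique solution. It depends holomorphically on the centers and radii, and its Taylor coefficients are real if $q$ is real. Moreover, uniformly on $\Delta$,
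\begin{equation}\label{eq:ab}
a_i^s=1+O(d^{-2}),\qquad b_i^s=O(D_i^{-1}),\qquad b_i^s(0)=\beta_i^s+O(d^{-2}D_i^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
In each summand $1/y=O(D_i^{-1})$, so $\rho_j^2/y$ stays in a small disk around the origin. The sums in~\eqref{eq:system} therefore define a linear operator of norm $O(d^{-1})$ for the supremum norm. This operator is holomorphic in the centers and radii, and it preserves real Taylor coefficients when they are real. The Neumann series gives the first assertions, together with a uniform bound for the solution. The second equation then yields $b_i^s=O(D_i^{-1})$, and the first one yields $a_i^s=1+O(d^{-2})$. Inserting the latter in the second equation at $\zeta=0$ gives the last estimate.
\end{proof}

On each sheet, define
\begin{equation}\label{eq:AB}
\begin{aligned}
A(z)&=1-\sum_{(j,\sigma)}\frac{\sigma\rho_j}{z-p_j^\sigma}\,b_j^{-\sigma}\Bigl(\frac{\rho_j^2}{z-p_j^\sigma}\Bigr),\\
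B(z)&=\sum_{(j,\sigma)}\frac{\sigma\rho_j}{z-p_j^\sigma}\,a_j^{-\sigma}\Bigl(\frac{\rho_j^2}{z-p_j^\sigma}\Bigr),
\end{aligned}
\end{equation}
where the sums run over all the holes of the sheet. These functions are holomorphic outside the disks $|z-p_j^\sigma|\leq\frac12|\rho_j|^2$, with $A(\infty)=1$ and $B(\infty)=0$. By~\eqref{eq:ab}, on this whole domain we have
\begin{equation}\label{eq:AB-approx}
A=1+O(d^{-1}),\qquad B=\sum_{(j,\sigma)}\frac{\sigma\rho_j}{z-p_j^\sigma}+O(d^{-2}).
\end{equation}

Let $\mathcal A_i$ be the annulus $\frac12|\rho_i|^2<|\zeta|<2$, which is invariant under $\zeta\mapsto\rho_i^2/\zeta$. Given a function $f$ on the sheet containing $(i,s)$, we write $f_i^s(\zeta)=f(p_i^s+\zeta)$, and denote by $\Res_i^sf$ the coefficient of $\zeta^{-1}$ in the Laurent series of $f_i^s$ on $\mathcal A_i$.

\begin{lemma}\label{lem:gluing}
For all $\zeta\in\mathcal A_i$,
\begin{equation}\label{eq:gluing}
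A_i^-(\zeta)=\frac{\rho_i}{\zeta}\,B_i^+\Bigl(\frac{\rho_i^2}{\zeta}\Bigr),\qquad
B_i^-(\zeta)=-\frac{\rho_i}{\zeta}\,A_i^+\Bigl(\frac{\rho_i^2}{\zeta}\Bigr).
\end{equation}
Furthermore,
\begin{equation}\label{eq:residues}
\begin{aligned}
\Res_i^{-s}A^2=\Res_i^sB^2&=2s\rho_i\beta_i^s+O(d^{-2}D_i^{-1}),\\
\Res_i^s(AB)&=s\rho_i+O(d^{-2}).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Comparing~\eqref{eq:AB} with~\eqref{eq:system}, we get
\begin{equation}\label{eq:local}
A_i^s(\zeta)=a_i^s(\zeta)-\frac{s\rho_i}{\zeta}\,b_i^{-s}\Bigl(\frac{\rho_i^2}{\zeta}\Bigr),\qquad
B_i^s(\zeta)=b_i^s(\zeta)+\frac{s\rho_i}{\zeta}\,a_i^{-s}\Bigl(\frac{\rho_i^2}{\zeta}\Bigr),
\end{equation}
and~\eqref{eq:gluing} follows by substitution. For bounded holomorphic functions $f=\sum f_n\zeta^n$ and $h=\sum h_n\zeta^n$ on $\Delta$, let
\[
[f,h]=\sum_{n\geq0}\rho_i^{2n}f_nh_n,
\]
which is the coefficient of $\zeta^{-1}$ in $\zeta^{-1}f(\zeta)h(\rho_i^2/\zeta)$. This pairing is symmetric and satisfies $[1,h]=h(0)$. Cauchy's estimates give $[f,h]=O(\|f\|_\infty\|h\|_\infty)$. From~\eqref{eq:local} we obtain
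\[
\Res_i^{-s}A^2=\Res_i^sB^2=2s\rho_i[a_i^{-s},b_i^s],\qquad
\Res_i^s(AB)=s\rho_i\bigl([a_i^+,a_i^-]-[b_i^+,b_i^-]\bigr),
\]
so~\eqref{eq:residues} is a consequence of~\eqref{eq:ab}.
\end{proof}

\section{The construction of the surfaces of genus two}\label{sec:construction}

In this section we turn $A$ and $B$ into Weierstrass data, write the period problem as nine equations for $q$, and solve them near $q_0$.

\subsection{The Weierstrass data}\label{subsec:data}
Assume that $q$ is real. Remove the disks $|z-p_i^s|\leq\frac12\rho_i^2$ from the sheets, and identify $p_i^-+\zeta$ with $p_i^++\rho_i^2/\zeta$ for all $\zeta\in\mathcal A_i$. We obtain a connected Riemann surface $M$ made of three planes and four necks, so it has genus two and three punctures. The four circles $|\zeta|=\rho_i$ divide it into three closed regions $M_n\subset C_n$. On $M_n$ consider the forms
\begin{equation}\label{eq:forms}
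\phi_1=(A^2-B^2)\,\df z,\qquad \phi_2=(-1)^n\sqrt{-1}\,(A^2+B^2)\,\df z,\qquad\phi_3=2AB\,\df z.
\end{equation}
By~\eqref{eq:gluing}, each identification interchanges $A^2\df z$ with $-B^2\df z$ and preserves $AB\,\df z$. Since the necks join sheets of opposite parity, \eqref{eq:forms} defines three holomorphic forms on $M$. They satisfy $\phi_1^2+\phi_2^2+\phi_3^2=0$, and the associated metric is $(|A|^2+|B|^2)^2|\df z|^2$, which is regular and complete by~\eqref{eq:AB-approx}. Hence
\[
X=\pRe\int(\phi_1,\phi_2,\phi_3)
\]
is a complete minimal immersion, possibly multivalued.

We will need explicit primitives on each sheet. Let $f$ be either $A^2-B^2-1$ or $2AB$. Since $f$ vanishes at infinity, Liouville's theorem shows that it is the sum of its principal parts $\sum_{m\geq1}c_{j,m}^\sigma(z-p_j^\sigma)^{-m}$ at the holes of the sheet. The coefficients are real, so
\begin{equation}\label{eq:primitive}
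I[f](z)=\sum_{(j,\sigma)}\Bigl(c_{j,1}^\sigma\log|z-p_j^\sigma|-\sum_{m\geq2}\frac{c_{j,m}^\sigma}{m-1}\pRe\,(z-p_j^\sigma)^{1-m}\Bigr)
\end{equation}
is a single-valued primitive of $\pRe(f\,\df z)$. Thus $\xi=\pRe z+I[A^2-B^2-1]$ and $\eta=I[2AB]$ are primitives of $\pRe\phi_1$ and $\pRe\phi_3$ on each $M_n$. Define
\begin{equation}\label{eq:PQF}
\begin{gathered}
P_i=\xi_i^+(\rho_i)-\xi_i^-(\rho_i),\qquad Q_i=\eta_i^+(\rho_i)-\eta_i^-(\rho_i),\\
F_i=\frac{1}{2\rho_i}\bigl(\Res_i^+B^2+\Res_i^-B^2\bigr).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:periods}
Suppose that $q$ is real and
\begin{equation}\label{eq:period-problem}
\begin{gathered}
P_1=P_2=P_3=P_4=0,\qquad Q_1=Q_2,\qquad Q_3=Q_4,\\
F_1=F_2=0,\qquad F_3=F_4.
\end{gathered}
\end{equation}
Then $X$ is single-valued on $M$ and, after a translation, symmetric about $x_2=0$. It has finite total curvature and three horizontal embedded ends. The logarithmic growth of the end in $M_n$ is $\gamma_n=2\sum\Res_j^\sigma(AB)$, where the sum runs over the holes of $C_n$.
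\end{lemma}

\begin{proof}
Since $B^2=O(z^{-2})$ at infinity, its residues add up to zero on each sheet. Therefore $\sum_i\rho_iF_i=0$, and~\eqref{eq:period-problem} forces all the $F_i$ to vanish. By the identity in~\eqref{eq:residues}, we get $\Res_i^s(A^2+B^2)=2\rho_iF_i=0$ at every hole. Integrating the principal parts term by term, we find a single-valued primitive of $A^2+B^2$ on each $M_n$ which is real on the real axis. This gives a primitive $\chi$ of $\pRe\phi_2$ on each $M_n$ that vanishes on the real axis.

The map $(\xi,\chi,\eta)$ has a constant jump across each circle $|\zeta|=\rho_i$. Evaluating at $\zeta=\rho_i$, we see that the jump is $(P_i,0,Q_i)$. By~\eqref{eq:period-problem}, all four jumps disappear after adding suitable constants to $\eta$ on $M_1$ and $M_3$. We take the resulting map as $X$. Complex conjugation on the sheets is well defined on $M$, preserves $\xi$ and $\eta$, and changes the sign of $\chi$, which gives the symmetry.

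Finally, the residues of $A^2=(A^2+B^2)-B^2$ also add up to zero on each sheet. Hence, at infinity, $x_1+ix_2$ equals $z+O(|z|^{-1})$ on $M_1$ and $M_3$, and $\bar z+O(|z|^{-1})$ on $M_2$, whereas $x_3=\gamma_n\log|z|+O(1)$. The forms~\eqref{eq:forms} are meromorphic at the punctures, so the total curvature is finite.
\end{proof}

\subsection{The analysis of the periods}
In~\eqref{eq:PQF}, the expression~\eqref{eq:primitive} is evaluated only at the points $z=p_i^s+\rho_i$. There each difference $z-p_j^\sigma$ is real, with a sign that does not depend on $q$. We can thus extend $P_i$ and $Q_i$ holomorphically to $\mathcal U$, by dropping the real parts and reading $\log|y|$ as the principal value of $\log(\pm y)$ with the appropriate sign. This convention is in force throughout the subsection. The functions $F_i$ are already holomorphic on $\mathcal U$.

\begin{proposition}\label{prop:limits}
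The following limits hold uniformly on $\mathcal U$ as $d\to+\infty$.
\begin{enumerate}[label=(\alph*)]
\item The periods around the necks satisfy
\begin{align*}
\frac{d}{2\lambda}F_1&\to v+t-\rho u,\\
\frac{R}{2\lambda^2}F_2&\to k+uv-tu-u^2,\\
\frac{d}{2\lambda^2}(F_3-F_4)&\to\frac{\delta_4-\delta_3}{4}-k-v^2+\rho u^2.
\end{align*}
\item The horizontal jumps satisfy
\[
\frac dL\,(P_1,P_2,P_3,P_4)\to(-\delta_1,-\delta_2,\delta_3+4,\delta_4-4).
\]
\item The vertical jumps satisfy
\[
\frac{Q_1-Q_2}{L}\to8\rho-4,\qquad\frac{Q_3-Q_4}{\lambda L}\to-8t.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with item (a). By~\eqref{eq:residues},
\begin{equation}\label{eq:force}
F_i=\beta_i^+-\beta_i^-+O(d^{-2}D_i^{-1}).
\end{equation}
Since $d^{-2}=\lambda^2/L$, the error term does not contribute to any of the three limits. We compute the $\beta_i^s$ from~\eqref{eq:parameters} and~\eqref{eq:beta}, using that $d/R=\lambda u$ and $p_1^+/R=\lambda^2uv$. For the first neck,
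\begin{align*}
d\beta_1^+&=-\frac{\rho\lambda u}{1-\lambda^2uv}+\frac{1+\lambda t}{1-\lambda v}-\frac{1-\lambda t}{1+\lambda v}=\lambda(2v+2t-\rho u)+O(\lambda^3),\\
d\beta_1^-&=\lambda\rho u+O(\lambda^3).
\end{align*}
For the second one,
\begin{align*}
R\beta_2^+&=\frac{1+\lambda^2k}{1-\lambda^2uv}-\frac{1+\lambda t}{1-\lambda u}-\frac{1-\lambda t}{1+\lambda u}\\
&=-1+\lambda^2(k+uv-2tu-2u^2)+O(\lambda^4),\\
R\beta_2^-&=-\frac{1+\lambda^2k}{1-\lambda^2uv+\lambda^3u(\delta_2-\delta_1)}=-1-\lambda^2(k+uv)+O(\lambda^3).
\end{align*}
For the last two necks,
\begin{align*}
d\beta_3^+&=\frac{\rho_4}{2+\lambda^2(\delta_3-\delta_4)},&
d\beta_3^-&=\frac{\rho_1}{1-\lambda v}-\frac{\rho\lambda u}{1-\lambda u}-\frac{\rho_4}{2},\\
d\beta_4^+&=\frac{-\rho_3}{2+\lambda^2(\delta_3-\delta_4)},&
d\beta_4^-&=\frac{-\rho_1}{1+\lambda v}-\frac{\rho\lambda u}{1+\lambda u}+\frac{\rho_3}{2}.
\end{align*}
As $\rho_3+\rho_4=2$, it follows that
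\begin{align*}
d(\beta_3^+-\beta_4^+)&=1+\tfrac12\lambda^2(\delta_4-\delta_3)+O(\lambda^4),\\
d(\beta_3^--\beta_4^-)&=1+2\lambda^2(k+v^2-\rho u^2)+O(\lambda^4).
\end{align*}
Item (a) follows by inserting these expansions in~\eqref{eq:force}.

To deal with the other two items, observe that~\eqref{eq:ab} and~\eqref{eq:local} give
\[
(A^2-B^2-1)_i^s=-\frac{\rho_i^2}{\zeta^2}+O(d^{-1}),\qquad(2AB)_i^s=\frac{2s\rho_i}{\zeta}+O(d^{-1})
\]
on $\mathcal A_i$. The coefficient of $\zeta^{-m}$ in each error term is $O\bigl(d^{-1}(|\rho_i|^2/2)^m\bigr)$, uniformly in $m$. Hence these errors contribute $O(d^{-1})$ to the series over $m\geq2$ in~\eqref{eq:primitive}. Write $r_i^s=\Res_i^s(A^2-B^2)$, which is $O(d^{-1})$. Taking into account~\eqref{eq:residues} and the fact that all the logarithms are $O(L)$, we obtain
\begin{align}
\xi_i^s(\rho_i)&=p_i^s+2\rho_i+\sum_{(j,\sigma)\sim(i,s)}r_j^\sigma\log|p_i^s-p_j^\sigma|+O(d^{-1}),\label{eq:xi}\\
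\eta_i^s(\rho_i)&=2s\rho_i\log\rho_i+\sum_{(j,\sigma)\sim(i,s)}2\sigma\rho_j\log|p_i^s-p_j^\sigma|+O(d^{-1}).\label{eq:eta}
\end{align}

As for item (b), \eqref{eq:residues} gives $r_i^s=-2s\rho_i(\beta_i^++\beta_i^-)+O(d^{-3})$. The above values of $\beta_i^s$ yield
\begin{equation}\label{eq:r}
r_1^s,r_2^s=O\Bigl(\frac\lambda d\Bigr),\qquad r_3^s=-\frac{2s}{d}+O\Bigl(\frac\lambda d\Bigr),\qquad r_4^s=\frac{2s}{d}+O\Bigl(\frac\lambda d\Bigr).
\end{equation}
Since $\lambda L\to0$, the terms $O(\lambda/d)$ are absorbed by the error in~\eqref{eq:xi}. Recall also that $d\lambda^2=L/d$. For $i\in\{1,2\}$, we get
\[
P_i=-\frac Ld\,\delta_i+\frac2d\bigl(\log|p_i^+-d|-\log|p_i^++d|\bigr)+O(d^{-1})=-\frac Ld\,\delta_i+O(d^{-1}),
\]
and the other two necks give
\[
P_3=\frac Ld\,\delta_3+\frac4d\log(2d)+O(d^{-1}),\qquad P_4=\frac Ld\,\delta_4-\frac4d\log(2d)+O(d^{-1}).
\]
This proves item (b).

Finally, \eqref{eq:eta} gives
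\[
Q_1=4\rho\log R-4L+O(1),\qquad Q_2=4(\rho_1-1)\log R+O(1)=O(1).
\]
Since $\log R=2L+O(\log L)$, the first limit in item (c) follows. Using that $\lambda^2=O(d^{-1})$, we also get from~\eqref{eq:eta} that
\begin{align*}
Q_3&=4\rho_3\log\rho_3+4\rho_4\log(2d)-2\rho_1\log(d-p_1^+)-2\rho\log(R-d)+O(d^{-1}),\\
Q_4&=4\rho_4\log\rho_4+4\rho_3\log(2d)-2\rho_1\log(d+p_1^+)-2\rho\log(R+d)+O(d^{-1}).
\end{align*}
The quantities $\rho_3-\rho_4$, $p_1^+/d$, $d/R$ and $d^{-1}$ are all $O(\lambda)$. Therefore,
\[
Q_3-Q_4=4(\rho_4-\rho_3)L+O(\lambda)=-8t\lambda L+O(\lambda),
\]
which gives the second limit.
\end{proof}

\subsection{Solving the period problem}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $\Phi_d:\mathcal U\to\C^9$ be the holomorphic map whose components are the nine normalized periods in Proposition~\ref{prop:limits}, and let $\Phi_\infty$ be its limit. The zeros of $\Phi_d$ are the solutions of~\eqref{eq:period-problem}.

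The six components of $\Phi_\infty$ given by items (b) and (c) form an invertible affine function of $(t,\rho,\delta_1,\ldots,\delta_4)$, which vanishes at
\[
t=0,\qquad\rho=\tfrac12,\qquad(\delta_1,\delta_2,\delta_3,\delta_4)=(0,0,-4,4).
\]
For these values, the other three equations read
\begin{equation}\label{eq:reduced}
v-\tfrac12u=0,\qquad k+uv-u^2=0,\qquad2-k-v^2+\tfrac12u^2=0.
\end{equation}
They are solved by $(u,v,k)=(2\sqrt2,\sqrt2,4)$, where their Jacobian is
\[
\det\begin{pmatrix}-\frac12&1&0\\-3\sqrt2&2\sqrt2&1\\2\sqrt2&-2\sqrt2&-1\end{pmatrix}=-\sqrt2\neq0.
\]
Hence $q_0$ is a non-degenerate zero of $\Phi_\infty$.

Since the maps are holomorphic, $\Phi_d\to\Phi_\infty$ in the $C^1$ topology near $q_0$. By the inverse function theorem, there is a ball centered at $q_0$ in which $\Phi_d$ has exactly one zero $q(d)$ for all large $d$. This zero is non-degenerate and tends to $q_0$. It is real by uniqueness, because $\Phi_d$ commutes with complex conjugation. It depends real-analytically on $d$ by the implicit function theorem, because $\Phi_d(q)$ is analytic in $(d,q)$.

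Define $\Sigma_d$ as the surface given by Lemma~\ref{lem:periods} for $q=q(d)$. Its total curvature is $-4\pi(2+3-1)=-16\pi$ by the Jorge--Meeks formula~\cite{JM}. By~\eqref{eq:residues},
\[
(\gamma_1,\gamma_2,\gamma_3)=2\bigl(-\rho_1-\rho_2,\ \rho_1+\rho_2-2,\ 2\bigr)+O(d^{-2})\to(-3,-1,4),
\]
which proves item (i). By~\eqref{eq:ab} and~\eqref{eq:local}, we have $A_i^-=1+O(d^{-1})$ and $B_i^-=-\rho_i/\zeta+O(d^{-1})$ on $\mathcal A_i$. Consequently, up to a translation, $X$ differs from the catenoid
\begin{equation}\label{eq:catenoid}
x_1\pm ix_2=\zeta+\frac{\rho_i^2}{\bar\zeta},\qquad x_3=-2\rho_i\log\frac{|\zeta|}{\rho_i}
\end{equation}
by $O(d^{-1})$ in every $C^m$ norm on the annulus $\mathcal N_i=\{\frac34\rho_i\leq|\zeta|\leq\frac43\rho_i\}$, where $\zeta=z-p_i^-$. The waist radius of~\eqref{eq:catenoid} is $2\rho_i$. By~\eqref{eq:xi} and~\eqref{eq:r}, the horizontal part of the translation is $(p_i^-+o(1),0)$. Item (ii) now follows from~\eqref{eq:parameters} and $q(d)\to q_0$.
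\end{proof}

\begin{remark}
Without the constant $2$ in the last equation of~\eqref{eq:reduced}, the only solution would have $u=0$, which sends the second neck to infinity. This constant comes from the residues $r_3^s$ and $r_4^s$ in~\eqref{eq:r}, that is, from the horizontal periods of the conjugate surface around the upper necks. Geometrically, these necks are tilted by an angle of order $1/d$ and have height of order $\log d$, so they meet the top sheet slightly closer to each other than they meet the middle one.
\end{remark}

\section{The geometry of the surfaces $\Sigma_d$}\label{sec:geometry}

Let $N$ be a unit normal to a minimal immersion $X$, and let $\pi:\R^3\to\R^2$ be the vertical projection. The Killing field $e_3=(0,0,1)$ produces the Jacobi function $\nu=\langle N,e_3\rangle$, and $\pi\circ X$ is a local diffeomorphism wherever $\nu\neq0$. As in~\cite[Section~4]{MT}, we first determine the nodal domains of this function and then prove that they are graphs.

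\subsection{The nodal domains}

\begin{lemma}\label{lem:nodal}
If $d$ is large enough, then $\Sigma_d$ has the following properties:
\begin{enumerate}[label=(\alph*)]
\item The zero set of $\nu$ is a finite union of disjoint Jordan curves along which $\df\nu\neq0$. Each of them is mapped by $\pi\circ X$ diffeomorphically onto a convex curve with positive curvature.
\item There are exactly three nodal domains $S_1,S_2,S_3$, and $S_n$ contains the $n$-th end.
\item Each nodal curve lies between $S_n$ and $S_{n+1}$ for some $n\in\{1,2\}$, and the vector $e_3$, which is tangent to the surface along the curve, points into $S_{n+1}$.
\end{enumerate}
More precisely, there are four nodal curves, one near the waist of each neck.
\end{lemma}

\begin{proof}
For a suitable choice of $N$, the data~\eqref{eq:forms} give
\[
\nu=(-1)^n\,\frac{|A|^2-|B|^2}{|A|^2+|B|^2}\qquad\text{on }M_n.
\]
At a point of $M_n$ outside the annuli $\mathcal N_i$, the term of the nearest hole in~\eqref{eq:AB-approx} has modulus at most $\frac34$, and the other terms are $O(d^{-1})$. Hence $|B|<|A|$ and $\nu\neq0$ at such points. On $\mathcal N_i$, the surface is smoothly close to the catenoid~\eqref{eq:catenoid}. The function $\nu$ of the catenoid vanishes only along its waist, which is a horizontal circle, and it does so transversally. Therefore $\mathcal N_i$ contains exactly one nodal curve, which is smoothly close to $|\zeta|=\rho_i$. This gives (a) and (b), with $S_n$ a small perturbation of the interior of $M_n$. Item (c) holds because in~\eqref{eq:catenoid} the side $|\zeta|>\rho_i$, which belongs to the sheet of lower index, lies below the waist.
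\end{proof}

\subsection{Embeddedness}
The next criterion does not require the surface to be close to any limit.

\begin{proposition}\label{prop:criterion}
Let $X:M\to\R^3$ be a complete oriented minimal immersion with finite total curvature and three horizontal embedded ends, whose logarithmic growths satisfy $\gamma_1<\gamma_2<\gamma_3$. If properties (a), (b) and (c) of Lemma~\ref{lem:nodal} hold, then each nodal domain of $\nu$ is a vertical graph and $X$ is a proper embedding.
\end{proposition}

\begin{proof}
We divide the argument into three claims.

\medskip
\textbf{Claim 1.} \emph{Let $\alpha$ be a nodal curve, and let $K$ be the closed convex disk bounded by its projection. A collar of $\alpha$ on either side projects homeomorphically onto an outer collar of $\partial K$. The height function of this collar has derivative $+\infty$ along the outer normal of $K$ if $e_3$ points into the collar, and $-\infty$ otherwise.}

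We identify $\alpha$ with its image, and parametrize it so that $\pi\circ\alpha$ has unit speed. Along $\alpha$, the normal $N$ is horizontal and orthogonal to $\partial K$, and we may assume that it points into $K$. The second fundamental form then satisfies $\II(\alpha',\alpha')=\langle\alpha'',N\rangle>0$. Differentiating $\nu=0$ along $\alpha$ gives $\II(\alpha',e_3)=0$. Since $\alpha'$ and $e_3$ span the tangent plane and $\II$ is traceless, we deduce that $\II(e_3,e_3)<0$.

Let $\varrho$ be the signed distance to the cylinder $\partial K\times\R$, positive outside. Near $\alpha$, the surface is a normal graph over this cylinder. It can thus be parametrized by $(\theta,\tau)$, where $\theta\in\partial K$ and $\tau$ is the height above the point of $\alpha$ lying over $\theta$. The surface is tangent to the cylinder along $\alpha$, so
\[
\varrho=-\tfrac12\II(e_3,e_3)\,\tau^2+O(\tau^3),
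\]
with a positive leading coefficient. On each side of $\alpha$ we can solve for $\tau$, and get $\tau\sim\pm c(\theta)\sqrt\varrho$ with $c(\theta)>0$. The claim follows.

\medskip
\textbf{Claim 2.} \emph{The disks associated with the boundary curves of $S_n$ are pairwise disjoint, and $S_n$ is the graph of a function $f_n$ over the complement $\Omega_n$ of their union. Moreover, $f_n$ extends continuously to $\overline\Omega_n$.}

Attach to each boundary curve of $\overline S_n$ an abstract copy of its disk $K$, and extend $\pi\circ X$ by the inclusion of $K$ in $\R^2$. The extended map is a local homeomorphism, because of Claim 1 and the fact that $\nu\neq0$ on $S_n$. It is proper, since the only end of $S_n$ is a graph over the exterior of a disk. Hence it is a covering map of $\R^2$. Its domain is connected, so it is a homeomorphism, and this proves the claim.

\medskip
Call a disk \emph{lower} if its nodal curve lies between $S_1$ and $S_2$, and \emph{upper} otherwise. Claim 2 for $n=2$ shows that all the disks are pairwise disjoint, and we have $\Omega_2=\Omega_1\cap\Omega_3$.

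\medskip
\textbf{Claim 3.} \emph{We have $f_1\leq f_2\leq f_3$ on $\overline\Omega_2$. The first inequality is strict except on the boundaries of the lower disks, and the second one is strict except on the boundaries of the upper disks.}

The function $f_2-f_1$ tends to $+\infty$ at infinity because $\gamma_1<\gamma_2$, so it attains a minimum on $\overline\Omega_2$. It is not constant, whence the strong maximum principle for the difference of two minimal graphs excludes a minimum in the connected open set $\Omega_2$. At the boundary of an upper disk, $f_1$ is smooth, whereas $f_2$ has derivative $-\infty$ in the direction entering $\Omega_2$ by Claim 1 and property (c). Hence the minimum is not attained there either. It is thus attained only on the boundaries of the lower disks, where $f_2-f_1=0$.

The argument for $f_3-f_2$ is the same. At the boundary of a lower disk, $f_3$ is smooth and $f_2$ has derivative $+\infty$ in the direction entering $\Omega_2$. The minimum is therefore attained only on the boundaries of the upper disks, where it equals zero.

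\medskip
Over an interior point of any of the disks there is exactly one point of $M$. Over a point of $\overline\Omega_2$, Claim 3 shows that distinct points of $M$ have distinct heights. Thus $X$ is an injective proper immersion, and hence an embedding.
\end{proof}

\subsection{Symmetries}

\begin{proof}[Proof of Theorem~\ref{thm:embeddedness}]
For large $d$, the surface $\Sigma_d$ is properly embedded by Theorem~\ref{thm:existence}(i), Lemma~\ref{lem:nodal} and Proposition~\ref{prop:criterion}. Let $K_i$ be the convex disk associated with the nodal curve of the $i$-th neck. It is symmetric about the $x_1$-axis and close to a round disk of radius $2\rho_i$.

Let $\psi$ be an isometry of $\R^3$ that preserves $\Sigma_d$. It permutes the ends, so its linear part sends $e_3$ to $\pm e_3$. The sign is positive because $\{\gamma_1,\gamma_2,\gamma_3\}$, being close to $\{-3,-1,4\}$, is not invariant under a change of sign. Hence $\psi$ is the product of an isometry $\psi_0$ of $\R^2$ and a vertical translation. The latter is trivial, since $\psi$ preserves the compact nodal set of $\nu$.

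The growths are distinct, so $\psi$ preserves each end and each nodal domain. In particular, $\psi_0$ preserves $K_1\cup K_2$. The areas of these two disks tend to $4\pi$ and $\pi$, so $\psi_0$ preserves each of them and fixes their centroids, which are two different points of the $x_1$-axis. We conclude that $\psi$ is either the identity or the reflection about $x_2=0$. Every Costa--Hoffman--Meeks surface of genus two has at least six symmetries, so none of them is similar to $\Sigma_d$.

Finally, $K_3$ and $K_4$ are the disks associated with the nodal domain whose end has the largest growth in absolute value. The quotient of the distance between them by the sum of their diameters is therefore invariant under similarities. It depends continuously on $d$ and tends to $+\infty$, so it takes uncountably many values.
\end{proof}

\end{document}
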